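\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Int}{int}
\newcommand{\cN}{\overline{N}}

\title{Hereditarily decomposable homogeneous continua are circles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A continuum is hereditarily decomposable if each of its nondegenerate subcontinua is a union of two proper subcontinua. We prove that the circle is the only nondegenerate homogeneous continuum with this property, which answers a question of Krasinkiewicz and Minc. More generally, every nondegenerate homogeneous continuum other than a solenoid contains arbitrarily small nondegenerate indecomposable continua, and every homogeneous curve that contains an arc is a solenoid or contains a pseudo-arc. This extends results of Hagopian, and of Krupski and Prajs.
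\end{abstract}

\section{Introduction}
By a {\it continuum} we mean a nonempty compact connected metric space, and by a {\it curve} a one-dimensional continuum. A continuum is {\it homogeneous} if its homeomorphism group acts on it transitively. It is {\it decomposable} if it is a union of two proper subcontinua, and {\it indecomposable} otherwise. A central theme in the classification of homogeneous continua is how homogeneity interacts with indecomposability. In the plane the picture is complete. By the theorem of Hoehn and Oversteegen \cite{HO}, the nondegenerate homogeneous continua there are the circle, the pseudo-arc and the circle of pseudo-arcs, so all but the circle are full of indecomposable continua. Outside the plane, Boro\'nski, Prier, Smith and Sturm \cite{BPSS} recently studied the extreme case in which all subcontinua are indecomposable, and proved that even homogeneity with respect to continuous surjections then forces tree-likeness. We consider the opposite extreme, which is the subject of the following problem, posed independently by Krasinkiewicz and Minc more than forty years ago (see \cite{Lewis}, \cite{Prajs}).

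\begin{question}[Krasinkiewicz, Minc]\label{KMq}
Is every nondegenerate hereditarily decomposable homogeneous continuum a simple closed curve?
\end{question}

We show that the answer is yes.

\begin{theorem}\label{main}
Suppose $X$ is a nondegenerate hereditarily decomposable homogeneous continuum. Then $X$ is a simple closed curve.
\end{theorem}

Theorem \ref{main} is a consequence of two local results. Throughout, the circle counts as a solenoid.

\begin{theorem}\label{local}
Suppose $X$ is a nondegenerate homogeneous continuum that is not a solenoid. Then every nonempty open subset of $X$ contains a nondegenerate indecomposable continuum.
\end{theorem}

\begin{theorem}\label{pseudo}
Suppose $X$ is a homogeneous curve that is not a solenoid. Then every arc in $X$ is a Hausdorff limit of pseudo-arcs contained in $X$.
\end{theorem}

Question \ref{KMq} had been answered under additional hypotheses. The locally connected case follows from Anderson's theorem that the circle and the Menger curve are the only locally connected homogeneous curves \cite{Anderson}. The planar case is due to Hagopian \cite{Hagopian75}, after Bing \cite{Bing60} had treated planar continua containing an arc. The atriodic case follows from the work of Ma\'ckowiak and Tymchatyn \cite{MT}. Since small nondegenerate subcontinua of solenoids are arcs, Theorem \ref{local} characterizes solenoids. It extends the characterization by Hagopian \cite{Hagopian77}, who assumed that all nondegenerate proper subcontinua are arcs; for a different extension see Krupski \cite{Krupski}. The closest earlier result is that of Krupski and Prajs \cite{KP}: a hereditarily unicoherent homogeneous continuum contains an arc or arbitrarily small nondegenerate indecomposable continua. Theorem \ref{local} removes the unicoherence assumption, and strengthens ``contains an arc'' to ``is a solenoid''. Theorem \ref{main} also answers Lipham's question whether a homogeneous continuum with proper dense meager composants must contain an indecomposable continuum \cite[Appendix]{Lipham}.

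Like Krupski and Prajs, we use the Effros Theorem to produce slightly displaced copies of a continuum and assemble new continua from them. Without unicoherence, the difficulty is that two copies that start apart may meet again. We overcome it in Lemma \ref{criterion}, a criterion for the existence of indecomposable subcontinua that applies to an arbitrary equivalence relation on $X$. In its proof the two copies are kept in different components of two fixed compact sets, used alternately. The criterion shows that an open set without nondegenerate indecomposable continua contains arcs. We then distinguish two cases, according to whether a single point can block all paths in some open set. If it can, we obtain the local product structure of a solenoid. If it cannot, then arcs can be folded freely, and a category argument in the manner of Bing \cite{BingPacific} produces pseudo-arcs.

We recall the remaining terminology. A continuum is {\it hereditarily decomposable} if all its nondegenerate subcontinua are decomposable, and {\it hereditarily indecomposable} if all its subcontinua are indecomposable. A {\it solenoid} is an inverse limit of circles whose bonding maps are covering maps. Every solenoid other than the circle is indecomposable. A continuum is {\it arc-like} if it admits maps to $[0,1]$ with fibers of arbitrarily small diameter. By \cite{BingPacific} there is only one nondegenerate hereditarily indecomposable arc-like continuum, up to homeomorphism. It is called the {\it pseudo-arc}.

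\section{Hereditarily decomposable continua}
Let $X$ be a continuum with metric $\rho$. For $A\subset X$ we put $N_\epsilon(A)=\{x:\rho(x,A)<\epsilon\}$ and $\cN_\epsilon(A)=\{x:\rho(x,A)\le\epsilon\}$. By $C(X)$ we denote the compact space of subcontinua of $X$ with the Hausdorff metric. By Zorn's Lemma, each member of a closed subset of $C(X)$ contains a member that is minimal with respect to inclusion. An arc $K$ from $a$ to $b$ is ordered so that $a<b$, and $K[x,y]$ is its subarc with endpoints $x$ and $y$.

Homeomorphisms of $X$ are compared in the supremum metric. An {\it $\epsilon$-push} is a homeomorphism of $X$ onto itself that moves each point by less than $\epsilon$. Its inverse is again an $\epsilon$-push. We use the theorem of Effros \cite{Effros} in its usual form; see \cite{Hagopian75}.

\medskip\noindent
{\bfseries Theorem} [Effros] {\itshape Let $X$ be a homogeneous continuum. For each $\epsilon>0$ there is a $\delta>0$ such that, whenever $\rho(x,y)<\delta$, some $\epsilon$-push takes $x$ to $y$. In particular, if $x_n\to x$ then there are homeomorphisms $g_n\to\mathrm{id}$ with $g_n(x)=x_n$.}
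\medskip

We also use the following standard facts; see \cite[Chapter V]{Nadler}.
\begin{itemize}
\item[(F1)] Any two components of a compact metric space are separated by a partition of the space into two closed sets.
\item[(F2)] If a continuum is a union of closed sets $E,E',D$, where $E$ and $E'$ are nonempty and disjoint, then some component of $D$ meets both $E$ and $E'$.
\item[(F3)] If $F$ is a proper closed subset of a continuum $T$, then each component of $F$ meets $\cl(T\setminus F)$.
\end{itemize}

The first lemma isolates the pattern found in Knaster's buckethandle continuum. It and the next lemma are of a classical kind (cf. \cite{Bellamy}, \cite{KM79}), and we prove them for completeness.

\begin{lemma}\label{nest}
Let $Z_0\supset Z_1\supset\cdots$ be compact metric spaces, and let $U_n,V_n$ be disjoint closed subsets of $Z_n$. Suppose that for each $n$
\begin{itemize}
\item[(1)] some continuum in $Z_n$ meets both $U_n$ and $V_n$,
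\item[(2)] $U_{n+1}\cup V_{n+1}\subset U_n$, and
\item[(3)] every continuum in $Z_{n+1}$ that meets both $U_{n+1}$ and $V_{n+1}$ also meets $V_n$.
\end{itemize}
Then $\bigcap_n Z_n$ contains a nondegenerate indecomposable continuum.
\end{lemma}
\begin{proof}
Let $\mathcal{K}_n$ be the set of continua in $Z_n$ that meet both $U_n$ and $V_n$. These sets are compact, nonempty and decreasing. Let $K$ be a minimal member of their intersection. Clearly $K$ is nondegenerate. Suppose that $K=A\cup B$, where $A$ and $B$ are proper subcontinua. By minimality there is an $n$ such that neither belongs to $\mathcal{K}_n$, and so neither belongs to $\mathcal{K}_{n+1}$. Since $K\in\mathcal{K}_{n+1}$, one of them meets $U_{n+1}$ and the other meets $V_{n+1}$. By (2) both meet $U_n$. One of them meets $V_n$, and therefore belongs to $\mathcal{K}_n$, a contradiction.
\end{proof}

\begin{lemma}\label{enlarge}
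Every proper subcontinuum $B$ of a hereditarily decomposable continuum $T$ lies in the interior of a proper subcontinuum of $T$.
\end{lemma}
\begin{proof}
Preimages of continua under the quotient map $T\to T/B$ are continua. A continuum that is minimal with respect to being mapped onto a given indecomposable continuum is itself indecomposable. Hence $T/B$ is hereditarily decomposable, and we may assume that $B=\{v\}$.

Suppose that no proper subcontinuum has $v$ in its interior. We construct sets as in Lemma \ref{nest}, with $Z_n=T$, $v\in\Int U_n$ and $\Int V_n\neq\emptyset$, starting from any such $U_0,V_0$. Given $U_n$ and $V_n$, the component of $v$ in $T\setminus\Int V_n$ is a proper subcontinuum, so it misses a point $x\in\Int U_n$. By (F1), $T\setminus\Int V_n$ is a union of disjoint closed sets $P\ni v$ and $P'\ni x$. Put $U_{n+1}=U_n\cap P$ and $V_{n+1}=U_n\cap P'$. These are neighborhoods of $v$ and $x$, and any continuum meeting both of them meets $V_n$. Now Lemma \ref{nest} contradicts hereditary decomposability.
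\end{proof}

Next we show that a hereditarily decomposable continuum has two disjoint ``ends'' joined by a continuum.

\begin{lemma}\label{ends}
Suppose $T$ is a nondegenerate hereditarily decomposable continuum. Then there are proper subcontinua $B_0,B_1$ of $T$, disjoint nonempty closed sets $F_0\subset B_0$ and $F_1\subset B_1$, and a continuum $S\subset B_0\cap B_1$, such that
\[T=F_0\cup B_1=F_1\cup B_0\]
and $S$ meets every component of $F_0$ and of $F_1$.
\end{lemma}
\begin{proof}
First suppose that some subcontinuum $C$ separates $T$, say $T\setminus C=O_0\cup O_1$ with $O_0,O_1$ open, nonempty and disjoint. Then $T_i=C\cup O_i$ is a continuum. By Lemma \ref{enlarge} there is a proper subcontinuum $S_i$ of $T_i$ that contains $C$ in its interior relative to $T_i$. Put
\[F_i=\cl(T_i\setminus S_i),\qquad B_i=T_i\cup S_{1-i},\qquad S=S_0\cup S_1.\]
Then $F_i\subset O_i$, and each component of $F_i$ meets $S_i$ by (F3). The other properties are immediate.

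Now suppose that no subcontinuum separates $T$. Write $T=A_0\cup A_1$ with $A_0,A_1$ proper subcontinua, and use Lemma \ref{enlarge} to find proper subcontinua $B_i$ with $A_i\subset\Int B_i$. The set $F_i=\cl(T\setminus B_{1-i})$ is a continuum that misses $A_{1-i}$. Therefore $F_i\subset B_i$ and $F_0\cap F_1=\emptyset$. Since $T=F_0\cup F_1\cup(B_0\cap B_1)$, by (F2) some component $S$ of $B_0\cap B_1$ meets both $F_0$ and $F_1$.
\end{proof}

\section{Indecomposability Criterion}
We begin with the construction on which the criterion rests. Informally, the hypothesis of the next lemma says that at either end of $S$ one can turn onto a nearby copy of $S$, and that the two copies are not joined at the opposite end.

\begin{lemma}\label{tracks}
Let $X$ be a homogeneous continuum. Let $Q_0,Q_1,S$ be subcontinua such that $Q_0\cap Q_1=\emptyset$ and $S$ meets both $Q_0$ and $Q_1$, and let $M_i$ be a compact neighborhood of $S\cup Q_i$. Suppose that for each $i\in\{0,1\}$ there are homeomorphisms $g_n,g_n'\to\mathrm{id}$ and continua $C_n\to Q_i$ such that
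\begin{itemize}
\item $g_n(Q_i)\cup g_n'(Q_i)\subset C_n$, and
\item $g_n(S)$ and $g_n'(S)$ lie in different components of $M_{1-i}$.
\end{itemize}
Then every neighborhood of $Q_0\cup S\cup Q_1$ contains a nondegenerate indecomposable continuum.
\end{lemma}
\begin{proof}
Fix $\eta>0$ with $\cN_{2\eta}(S\cup Q_i)\subset M_i$ for $i=0,1$, and put $L_i=\cN_\eta(S\cup Q_i)$. The indices of $Q$, $L$ and $M$ will be read modulo $2$.

\begin{claim}\label{switch}
Let $h$ be an $\eta$-push, let $\Gamma$ be a component of $L_{i-1}$, and let $\delta>0$. Then there are a homeomorphism $h'$ within $\delta$ of $h$ and a continuum $C\subset N_\delta(h(Q_i))$ such that $h(Q_i)\cup h'(Q_i)\subset C$ and $h'(S)\cap\Gamma=\emptyset$.
\end{claim}
\begin{proof}(of Claim \ref{switch})
If $h(S)$ misses $\Gamma$, take $h'=h$ and $C=h(Q_i)$. Otherwise $h(S)\subset\Gamma$. Put $f=hg_n^{-1}$, $h'=fg_n'$ and $C=f(C_n)$. Then $C\supset h(Q_i)\cup h'(Q_i)$. For large $n$ the two estimates hold, and both $f$ and $h'$ are $\eta$-pushes. If $h'(S)$ met $\Gamma$, it would be contained in $\Gamma$. Then $f^{-1}(\Gamma)$ would be a continuum in $M_{i-1}$ containing $g_n(S)$ and $g_n'(S)$, contrary to the hypothesis.
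\end{proof}

A {\it track} is a sequence of continua $J_0,R_1,J_1,\dots,R_m,J_m$, where $m\geq1$, together with $\eta$-pushes $h_1,\dots,h_m$, such that
\begin{itemize}
\item[(T1)] $J_k\subset N_\eta(Q_k)$ for $0\le k\le m$,
\item[(T2)] $R_k=h_k(S)$, $h_k(Q_{k-1})\subset J_{k-1}$ and $h_k(Q_k)\subset J_k$ for $1\le k\le m$, and
\item[(T3)] nonconsecutive terms of the sequence are disjoint.
\end{itemize}
By (T2), consecutive terms intersect. The sequence $Q_0,S,Q_1$ is a track, with $h_1=\mathrm{id}$.

\begin{claim}\label{double}
For every track as above and every $\epsilon>0$ there is a track
\begin{equation}\label{doubled}
J_0,R_1,\dots,J_{m-1},R_m,\;J_m',\;R_m',J_{m-1}',\dots,R_1',J_0'
\end{equation}
with $J_k'\subset N_\epsilon(J_k)$ and $R_k'\subset N_\epsilon(R_k)$ for all $k$.
\end{claim}
\begin{proof}(of Claim \ref{double})
Set $R_0=R_0'=\emptyset$. For $1\le k\le m$ let $\Gamma_k$ be the component of $L_{k-1}$ that contains the continuum $R_{k-1}\cup J_{k-1}\cup R_k$. We define $h_k'$ and $J_k'$ by downward induction, always applying Claim \ref{switch} with the same small $\delta$.

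First apply it with $h=h_m$, $i=m$ and $\Gamma=\Gamma_m$, and put $h_m'=h'$ and $J_m'=J_m\cup C$. Suppose that $h_{k+1}'$ is defined, and let $e_k=h_{k+1}'h_{k+1}^{-1}$. If $k\geq1$, apply Claim \ref{switch} with $h=e_kh_k$, $i=k$ and $\Gamma=\Gamma_k$, and put
\[h_k'=h',\qquad J_k'=e_k(J_k)\cup C.\]
This is a continuum, because both of its parts contain $e_kh_k(Q_k)$. It contains $h_{k+1}'(Q_k)$ and $h_k'(Q_k)$. If $k=0$, put $J_0'=e_0(J_0)$. Finally let $R_k'=h_k'(S)$.

By induction, $h_k'$ is within $(m-k+1)\delta$ of $h_k$, and each primed term lies in the $(m+1)\delta$-neighborhood of the corresponding original term. We take $\delta$ so small that all the maps $e_kh_k$ and $h_k'$ are $\eta$-pushes, that $J_k'\subset N_\eta(Q_k)$, and that $(m+1)\delta$ is less than $\epsilon$ and less than half the distance between any two nonconsecutive original terms. Since $k$ and $2m-k$ have the same parity, the sequence \eqref{doubled} satisfies (T1) and (T2).

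It remains to check (T3). For $1\le k\le m$, the continuum $R_{k-1}'\cup J_{k-1}'\cup R_k'$ lies in $L_{k-1}$, and its subset $R_k'$ misses the component $\Gamma_k$. Hence the whole continuum misses $\Gamma_k$, and so
\begin{equation}\label{apart}
(R_{k-1}'\cup J_{k-1}'\cup R_k')\cap(R_{k-1}\cup J_{k-1}\cup R_k)=\emptyset.
\end{equation}
Consider two nonconsecutive terms of \eqref{doubled}. If the corresponding original terms are distinct and nonconsecutive, the two terms are disjoint by the choice of $\delta$. Otherwise they lie on opposite sides of $J_m'$, and they are disjoint by \eqref{apart}.
\end{proof}

Starting with $\mathcal{T}_0=(Q_0,S,Q_1)$, choose tracks $\mathcal{T}_n$ and numbers $\epsilon_n>0$ as follows. Given $\mathcal{T}_n$, take $\epsilon_n$ so small that the closed $\epsilon_n$-neighborhoods of its nonconsecutive terms are disjoint, and $\epsilon_n\le\epsilon_{n-1}/2$ if $n\geq1$. Obtain $\mathcal{T}_{n+1}$ from Claim \ref{double} with $\epsilon=\epsilon_n/2$. Let $Z_n$ be the union of the closed $\epsilon_n$-neighborhoods of all terms of $\mathcal{T}_n$, and let $U_n$ and $V_n$ be those of the first and the last term.

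Then $Z_{n+1}\subset Z_n$, and conditions (1) and (2) of Lemma \ref{nest} hold. A continuum in $Z_{n+1}$ that meets $U_{n+1}$ and $V_{n+1}$ must meet the closed $\epsilon_{n+1}$-neighborhood of the middle term of $\mathcal{T}_{n+1}$, which is contained in $V_n$. So (3) holds too, and $Z_0$ contains a nondegenerate indecomposable continuum. As $\epsilon_0$ can be arbitrarily small, this proves Lemma \ref{tracks}.
\end{proof}

Given an equivalence relation on $X$, call a subcontinuum {\it transversal} if it meets at least two classes. Let $\mathcal{R}$ be the closure in $C(X)$ of the set of transversal continua. The relation need not be closed, nor invariant under any homeomorphisms.

\begin{example}
Let $X$ be the $\sin(1/x)$-curve, partitioned into its two arc components. Then the limit segment is the only minimal member of $\mathcal{R}$. The next lemma shows that nothing of this kind can occur in a hereditarily decomposable homogeneous continuum.
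\end{example}

\begin{lemma}[Indecomposability Criterion]\label{criterion}
Let $X$ be a homogeneous continuum with an equivalence relation. If $T$ is a minimal member of $\mathcal{R}$ and is nondegenerate, then every neighborhood of $T$ contains a nondegenerate indecomposable continuum.
\end{lemma}
\begin{proof}
We may assume that $T$ is hereditarily decomposable. Let $B_i$, $F_i$ and $S$ be given by Lemma \ref{ends}. Each $B_i$ has a compact neighborhood $M_i$ in $X$ that contains no transversal continuum. Indeed, otherwise some member of $\mathcal{R}$ would be contained in $B_i$, contradicting the minimality of $T$.

Fix $i\in\{0,1\}$ and let $j=1-i$. Put $F^n=\cN_{1/n}(F_i)$ and $B^n=\cN_{1/n}(B_j)$, where $n$ is so large that $F^n\subset M_i$ and $B^n\subset M_j$. Since $T=F_i\cup B_j$ belongs to $\mathcal{R}$, there is a transversal continuum $A_n\subset F^n\cup B^n$.

\begin{claim}\label{corner}
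Some component $D_n$ of $A_n\cap F^n$ contains points $x_n,y_n\in B^n$ that lie in different components of $M_j$.
\end{claim}
\begin{proof}(of Claim \ref{corner})
Since $A_n$ is transversal, it is not contained in $F^n$. Each component of $A_n\cap F^n$ lies in a single class, and by (F3) it meets $A_n\cap B^n$. Thus every class that meets $A_n$ meets $A_n\cap B^n$. Each component of $M_j$ lies in a single class, so $A_n\cap B^n$ meets at least two such components. By (F1), $A_n\cap B^n$ is a union of nonempty closed sets $E$ and $E'$ such that no component of $M_j$ meets both. Now apply (F2) to $A_n=E\cup E'\cup(A_n\cap F^n)$.
\end{proof}

Passing to a subsequence, we may assume that $D_n\to D$, $x_n\to x$ and $y_n\to y$. Then $D$ is contained in a component $Q_i$ of $F_i$, and $x,y\in Q_i\cap B_j$. By the Effros Theorem there are homeomorphisms $g_n,g_n'\to\mathrm{id}$ with $g_n(x)=x_n$ and $g_n'(y)=y_n$. The sets
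\[C_n=g_n(Q_i)\cup D_n\cup g_n'(Q_i)\]
are continua converging to $Q_i$. For large $n$ the continua $g_n(B_j)\ni x_n$ and $g_n'(B_j)\ni y_n$ are contained in $M_j$. Since $S\subset B_j$, it follows that $g_n(S)$ and $g_n'(S)$ lie in different components of $M_j$.

Doing this for $i=0,1$, we obtain disjoint continua $Q_0,Q_1$ that meet $S$, with $S\cup Q_i\subset B_i\subset\Int M_i$. Lemma \ref{tracks} now gives the conclusion.
\end{proof}

\begin{proposition}\label{arcs}
Let $X$ be a homogeneous continuum, and let $O\subset X$ be an open set that contains no nondegenerate indecomposable continuum. Then any two distinct points of a continuum $K\subset O$ are joined by an arc in $O$.
\end{proposition}
\begin{proof}
By an {\it $\epsilon$-chain} from $x$ to $y$ we mean a finite sequence of continua of diameter less than $\epsilon$, such that consecutive terms intersect, the first contains $x$ and the last contains $y$.

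\begin{claim}\label{chain}
For every continuum $L\subset O$ and every $\epsilon>0$, any two points of $L$ are joined by an $\epsilon$-chain in $N_\epsilon(L)$.
\end{claim}
\begin{proof}(of Claim \ref{chain})
Call two points of $X$ equivalent if they are equal or are joined by an $\epsilon$-chain in $N_\epsilon(L)$. If the claim fails, then $L$ is transversal, so it contains a minimal member $T$ of $\mathcal{R}$. No continuum of diameter less than $\epsilon$ in $N_\epsilon(L)$ is transversal, so $T$ is nondegenerate. Lemma \ref{criterion} then contradicts the assumption on $O$.
\end{proof}

Let $x,y\in K$. Choose $\epsilon$ with $\cN_\epsilon(K)\subset O$, and put $\epsilon_n=2^{-n}\epsilon$. We construct successive subdivisions $\mathcal{P}_n$ of $[0,1]$, a function $\gamma$ on their vertices, and for each interval $I\in\mathcal{P}_n$ a continuum $K_I$ that contains the images of both endpoints of $I$. Begin with $\mathcal{P}_0=\{[0,1]\}$, $K_{[0,1]}=K$, $\gamma(0)=x$ and $\gamma(1)=y$. Given $I\in\mathcal{P}_n$, join the images of its endpoints by an $\epsilon_{n+1}$-chain in $N_{\epsilon_{n+1}}(K_I)$ with at least two terms. Divide $I$ into equal intervals, assign the terms to them in order, and send each new vertex to a common point of the two adjacent terms.

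All continua that descend from $K_I$, for $I\in\mathcal{P}_n$, lie in $N_{\epsilon_n}(K_I)$. In particular the construction stays in $N_\epsilon(K)$, and for $n\geq1$ the oscillation of $\gamma$ on $I$ is at most $3\epsilon_n$. Hence $\gamma$ is uniformly continuous on a dense subset of $[0,1]$. It extends to a path from $x$ to $y$ in $O$, whose image contains the required arc.
\end{proof}

\section{Homogeneous continua that contain arcs}
We say that $X$ has a {\it bottleneck} if there are open sets $V\subset W$ and distinct points $a,t$ such that some arc in $W$ joins $a$ to $V$, and every path in $W$ from $a$ to $V$ passes through $t$. For instance, solenoids have bottlenecks and the Menger curve does not. We shall need the following known results.
\begin{itemize}
\item[(F4)] If $\dim X\le1$, then every map from a closed subset of $X$ to the unit circle $\mathbb{S}^1$ extends over $X$ \cite[Theorem VI 4]{HW}.
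\item[(F5)] A homogeneous continuum in which each point has an open neighborhood homeomorphic to the product of a zero-dimensional compact space and $\mathbb{R}$ is a solenoid \cite{AHO}; see also \cite[Section 1]{CH}.
\item[(F6)] Let $E,E'$ be disjoint finite subsets of a locally connected continuum $Y$. If each point of $Y$ is missed by some arc in $Y$ from $E$ to $E'$, then $Y$ contains two disjoint arcs from $E$ to $E'$. This is the case $n=2$ of the $n$-arc theorem; see \cite{Whyburn}.
\end{itemize}

In the next proof we construct a cross-section from a Whitney map, an idea that goes back to \cite{Whitney}.

\begin{lemma}\label{solenoid}
A homogeneous curve $X$ with a bottleneck is a solenoid.
\end{lemma}
\begin{proof}
Let $V,W,a,t$ be as in the definition, and let $K\subset W$ be an arc from $a$ to $b\in V$. Then $t\in K$, and $a<t<b$ because $V$ is open. If $x\in K$ and $x<t$, then every path in $W$ from $x$ to $V$ passes through $t$, since it can be preceded by $K[a,x]$.

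Choose $\eta>0$ with $N_{3\eta}(K)\subset W$ and $N_{3\eta}(b)\subset V$. Put $W'=N_\eta(K)$ and $V'=N_\eta(b)$. Let $O$ be an open neighborhood of $t$, disjoint from $V'$, each of whose points is the image of $t$ under an $\eta$-push. An {\it exit arc} is an arc in $W'$ from a point of $O$ to a point of $V'$. An exit arc starts at every point of $O$, namely a pushed copy of $K[t,b]$.

\begin{claim}\label{unique}
If $\alpha$ and $\beta$ are exit arcs starting at the same point $x$, then $\alpha\cap O=\beta\cap O$.
\end{claim}
\begin{proof}(of Claim \ref{unique})
Let $z\in O$, and let $h$ be an $\eta$-push with $h(t)=z$. Take points $x_n<t$ of $K$ converging to $t$, and $\eta$-pushes $g_n\to\mathrm{id}$ with $g_n(x_n)=t$. The points $z_n=hg_n(t)$ converge to $z$ and are different from $z$. The homeomorphism $(hg_n)^{-1}$ takes each path in $W'$ from $z$ to $V'$ to a path in $W$ from $x_n$ to $V$. Therefore each path in $W'$ from $z$ to $V'$ contains all the points $z_n$.

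Now suppose that $z\in(\alpha\cap O)\setminus\beta$. We can go from $z$ to $V'$ forward along $\alpha$, or backward along $\alpha$ to $x$ and then along $\beta$. The point $z$ is isolated in the intersection of these two paths, a contradiction.
\end{proof}

For $x\in O$ put $A(x)=\alpha\cup(X\setminus O)$, where $\alpha$ is any exit arc starting at $x$. This compact set is well defined by Claim \ref{unique}. It depends continuously on $x$, since the image of $\alpha$ under a sufficiently small push is again an exit arc. For $x,y\in O$ write $x\preceq y$ if $y\in A(x)$. This relation is closed in $O\times O$.

Let $\mu$ be a Whitney map, that is, a continuous real function on the nonempty compact subsets of $X$ that is strictly increasing with respect to inclusion. Define a continuous function on $O$ by $G(x)=\mu(A(t))-\mu(A(x))$. If $x<y$ are points of $O$ on an exit arc, then $A(y)\subsetneq A(x)$. Thus
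\begin{equation}\label{increase}
\text{$G$ is strictly increasing on $\alpha\cap O$, for every exit arc $\alpha$.}
\end{equation}

Choose a subarc $I=K[t^-,t^+]\subset O$ with $t^-<t<t^+$, so that $G(t^-)<0<G(t^+)$. There are $\tau>0$ and $0<\eta_1<\eta$ such that $\cN_{\eta_1}(I)\subset O$, and such that $G(h(t^-))<0$ and $G(h(t^+))>\tau$ for every $\eta_1$-push $h$. For such $h$, the arc $h(I)$ is an initial part of the exit arc $h(K[t^-,b])$. Let $D$ be a compact neighborhood of $t$, each of whose points is the image of $t$ under an $\eta_1$-push, and let $\Sigma=D\cap G^{-1}(0)$.

For $x\in\Sigma$ and $s\in[0,\tau]$ there is exactly one point $\Phi(x,s)\in O$ with
\[x\preceq\Phi(x,s)\quad\text{and}\quad G(\Phi(x,s))=s.\]
It lies in the compact set $\cN_{\eta_1}(I)$. The function $\Phi$ has a closed graph, so it is continuous. Note that $\Phi(x,0)=x$.

\begin{claim}\label{zero}
$\Sigma$ is zero-dimensional.
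\end{claim}
\begin{proof}(of Claim \ref{zero})
Otherwise the compact set $\Sigma$ contains a continuum $B$ with distinct points $x,y$. Choose $s>0$ such that the arcs $\alpha_x=\Phi(\{x\}\times[0,s])$ and $\alpha_y=\Phi(\{y\}\times[0,s])$ are disjoint. Let $\theta=\exp(2\pi iG/s)$ on $\alpha_x$, and $\theta=1$ on $B\cup\alpha_y\cup\Phi(B\times\{s\})$. The two formulas agree where both apply. By (F4), $\theta$ extends to a map $X\to\mathbb{S}^1$. For $z\in B$, the restriction of $\theta(\Phi(z,\cdot))$ to $[0,s]$ is a loop, and its degree is a locally constant function of $z$. This degree is $1$ at $x$ and $0$ at $y$, which contradicts the connectedness of $B$.
\end{proof}

We still have to show that exit arcs do not merge. For $p\in O$ let $P(p)=\{z\in\Sigma:z\preceq p\}$. If $x\in\Sigma$, then $P(x)=\{x\}$ by \eqref{increase}. Since $\preceq$ is closed and $\Sigma$ is compact, $t$ has an open neighborhood $D_1\subset O$ such that $P(p)\subset\Int D$ for all $p\in D_1$. Put $D_1^+=\{p\in D_1:G(p)\geq0\}$.

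\begin{claim}\label{clopen}
If $\Sigma'$ is clopen in $\Sigma$, then $\Omega(\Sigma')=\{p\in D_1^+:P(p)\cap\Sigma'\neq\emptyset\}$ is clopen in $D_1^+$.
\end{claim}
\begin{proof}(of Claim \ref{clopen})
The set is closed because $\Sigma'$ is compact and $\preceq$ is closed. Suppose that $p_n\to p$ in $D_1^+$ and $z\in P(p)\cap\Sigma'$. Write $z=h(t)$ with an $\eta_1$-push $h$. Then $p\in h(K[t,b])$. Take $g_n\to\mathrm{id}$ with $g_n(p)=p_n$. For large $n$ the map $g_nh$ is an $\eta_1$-push, so $g_nh(I)$ contains a point $z_n$ with $G(z_n)=0$. Both $z_n$ and $p_n$ lie on the exit arc $g_nh(K[t^-,b])$, and $G(p_n)\geq0$. Hence $z_n\preceq p_n$ by \eqref{increase}. Since $z$ is the only zero of $G$ on $h(I)$, we have $z_n\to z$. As $z\in\Int D$, for large $n$ the point $z_n$ belongs to $\Sigma$, and then to $\Sigma'$. Thus $p_n\in\Omega(\Sigma')$.
\end{proof}

Choose a clopen neighborhood $\Sigma_0$ of $t$ in $\Sigma$ and $s_0\in(0,\tau)$ with $\Phi(\Sigma_0\times[0,s_0])\subset D_1$. Let $x\in\Sigma_0$, and let $\Sigma'$ be a clopen subset of $\Sigma$ that misses $x$. Then $x\notin\Omega(\Sigma')$, so by Claim \ref{clopen} the whole arc $\Phi(\{x\}\times[0,s_0])$ misses $\Omega(\Sigma')$. By Claim \ref{zero} it follows that $P(\Phi(x,s))=\{x\}$ for all $s\in[0,s_0]$. Therefore $\Phi$ is an embedding of $\Sigma_0\times[0,s_0]$. Moreover,
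\[\Phi(\Sigma_0\times(0,s_0))=\{p\in\Omega(\Sigma_0):0<G(p)<s_0\},\]
and this set is open in $X$ by Claim \ref{clopen}. By homogeneity and (F5), $X$ is a solenoid.
\end{proof}

The next lemma holds in every dimension. The crookedness condition in its proof is a variant of those of Bing \cite{BingPacific} and of Krasinkiewicz and Minc \cite{KM77}. For the use of folds to obtain it, compare \cite{HO}.

\begin{lemma}\label{flexible}
If a homogeneous continuum $X$ has no bottleneck, then every arc in $X$ is a limit of pseudo-arcs contained in $X$.
\end{lemma}
\begin{proof}
We show in turn that arcs can be doubled, folded and made crooked.

\begin{claim}\label{hairpin}
Let $K$ be an arc from $a$ to $b$, let $a<a_1<b$ in $K$, and let $W\supset K$ and $V\ni b$ be open. Then some arc in $W$ has both endpoints in $V$ and meets $K[a,a_1]$.
\end{claim}
\begin{proof}(of Claim \ref{hairpin})
We may assume that $V\subset W\setminus K[a,a_1]$. For each $t\in K$ there is an arc $\beta_t\subset W\setminus\{t\}$ from $\{a,a_1\}$ to $V$. For $t=a$ take $K[a_1,b]$, and for $t\neq a$ use the absence of bottlenecks. By compactness there are finitely many of these arcs such that each point of $K$ is missed by one of them. Their union with $K$ is a locally connected continuum $Y$. Let $E$ be the finite set consisting of $b$ and their last points. By (F6), $Y$ contains two disjoint arcs from $\{a,a_1\}$ to $E$. Delete from each of them the part before its last point in $K[a,a_1]$, and join these two last points along $K[a,a_1]$. The result is the required arc.
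\end{proof}

\begin{claim}\label{fold}
Let $K$ be an arc from $a$ to $b$, let $a<c<d<b$ in $K$, and let $\epsilon>0$. Then there is an arc $K'$ from $a'$ to $b'$, with points $d'<c'$ on it, such that $a',b',c',d'$ are within $\epsilon$ of $a,b,c,d$ respectively, and
\[K'[a',d']\subset N_\epsilon(K[a,d]),\quad K'[d',c']\subset N_\epsilon(K[c,d]),\quad K'[c',b']\subset N_\epsilon(K[c,b]).\]
\end{claim}
\begin{proof}(of Claim \ref{fold})
Identify $K$ with $[0,1]$, and let $f:X\to K$ be a retraction. Choose $\sigma>0$ with $4\sigma<\min\{c,d-c,1-d\}$, and an open set $W_3\supset K$, such that $\rho(x,s)<\epsilon$ whenever $x\in W_3$, $s\in K$ and $|f(x)-s|\le3\sigma$. It suffices to find $K'\subset W_3$ with
\begin{equation}\label{goal}
\begin{gathered}
f(a')<\sigma,\quad f(b')>1-\sigma,\quad |f(c')-c|\le\sigma,\quad |f(d')-d|\le2\sigma,\\
f\le d+3\sigma\text{ on }K'[a',c'],\qquad f\geq c-\sigma\text{ on }K'[d',b'].
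\end{gathered}
\end{equation}
A {\it tail} at $x$ is an arc from $x$ to $\{f>1-\sigma\}$ on which $f>f(x)-\sigma$. There are open neighborhoods $W_1\subset W_2\subset W_3$ of $K$ such that, for $j=1,2$, each $x\in W_j$ with $f(x)<1$ has a tail in $W_{j+1}$. Indeed, it is enough to apply to $K[f(x),1]$ a small push that takes $f(x)$ to $x$.

Apply Claim \ref{hairpin} to $K[0,d]$, traversed from $d$ to $0$. We obtain an arc $H\subset W_1\cap\{f<d+\sigma\}$ with both endpoints in $\{f<\sigma\}$, and a point $e\in H$ with $d-\sigma\le f(e)\le d$. Let $a'$ be an endpoint of $H$, and order $H$ starting from $a'$. Let $c_0$ be the first point of $H$ after $e$ at which $f=c$. Let $E_0\subset W_2$ be a tail at $e$, and put
\[W=\bigl(W_2\cap\{f>c-\sigma\}\bigr)\setminus\bigl(H[a',e]\cap\{f\le d-2\sigma\}\bigr).\]
The continuum $H[e,c_0]\cup E_0$ lies in the open set $W$. It contains an arc from $c_0$ to $\{f>1-\sigma\}$, and a short initial part of this arc lies in $H[e,c_0]\cap\{f<c+\sigma\}$. By Claim \ref{hairpin} there is an arc $H'\subset W$ with both endpoints in $\{f>1-\sigma\}$, which contains a point $c'\in H[e,c_0]$ with $c\le f(c')<c+\sigma$.

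The point $c'$ divides $H'$ into two arcs starting at $c'$. On each of them take the first point at which $f=d+3\sigma$, and choose a tail in $W_3$ at that point. Let $E$ be the union of these two tails. Then $f>d+2\sigma$ on $E$, and so $E\cap H=\emptyset$. Let $L_1,L_2$ be the parts of the two arcs from $c'$ to their first points in $E$. On $L_1\cup L_2$ we have $c-\sigma<f\le d+3\sigma$.

Let $z$ be the first point of $H$ in $L_1\cup L_2$. Then $z\le c'$ on $H$, and we may assume that $z\in L_1$. Let $E'\subset E$ be an arc from the last point of $L_2$ to a point $b'$ with $f(b')>1-\sigma$. Put
\[K'=H[a',z]\cup L_1[z,c']\cup L_2\cup E'.\]
This is an arc. Indeed, $H[a',z]$ meets $L_1\cup L_2\cup E$ only at $z$, the arcs $L_1$ and $L_2$ meet only at $c'$, the set $L_1[z,c']$ misses $E$ because $z\notin E$, and $L_2$ meets $E$ only at its last point.

Let $d'$ be the earlier of the points $z$ and $e$ on $H$. If $d'=z$, then $z\in W\cap H[a',e]$, so $f(z)>d-2\sigma$. Thus in either case $|f(d')-d|\le2\sigma$, and $d'<c'$ on $K'$. Finally,
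\[K'[a',c']\subset H\cup L_1\quad\text{and}\quad K'[d',b']\subset H[e,c_0]\cup L_1\cup L_2\cup E.\]
This gives \eqref{goal} and proves Claim \ref{fold}.
\end{proof}

A {\it test} is a quadruple $(A,B,U,V)$, where $U,V$ are disjoint open subsets of $X$, and $A\subset U$ and $B\subset V$ are closed in $X$. A subset of $X$ is {\it crooked} for this test if it does not contain continua $P,Q$ with
\[P\cap Q\neq\emptyset,\qquad P\cap A\neq\emptyset=P\cap V,\qquad Q\cap B\neq\emptyset=Q\cap U.\]
These conditions on $(P,Q)$ pass to limits, so a crooked compact set has a crooked neighborhood. Call an arc from $x\in A$ to $y\in B$ {\it bad} if it has a point $z$ such that the part from $x$ to $z$ misses $V$ and the part from $z$ to $y$ misses $U$. An arc is crooked if and only if it has no bad subarc.

\begin{claim}\label{crooked}
For each test, every arc $K\subset X$ is a limit of crooked arcs.
\end{claim}
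\begin{proof}(of Claim \ref{crooked})
Let $K$ go from $a$ to $b$. In this proof we allow arcs to be degenerate. Call $s\in K$ {\it good} if for each $\epsilon>0$ there is a crooked arc in $N_\epsilon(K[a,s])$ from $N_\epsilon(a)$ to $N_\epsilon(s)$. The point $a$ is good. It suffices to prove that $b$ is good, since no proper subcontinuum of $K$ contains both $a$ and $b$. The arc $K$ can be divided into finitely many subarcs, each of which misses $A$ or misses $B$. By symmetry, we need only show that if $s$ is good, $s<s'$ and $K[s,s']\cap A=\emptyset$, then $s'$ is good.

Let $\epsilon>0$. Take a crooked arc very near $K[a,s]$ that begins near $a$ and ends very near $s$. By the Effros Theorem, attach at its last point a pushed copy of $K[s,s']$ that misses $A$. Follow the crooked arc until it first meets this copy, and then follow the copy to its end. We obtain an arc $M\subset N_\epsilon(K[a,s'])$ from $p\in N_\epsilon(a)$ to $q\in N_\epsilon(s')$, with a crooked initial subarc $J$ that contains $M\cap A$.

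If $M$ is crooked, we are done. Otherwise $M$ has a bad subarc, whose endpoint in $B$ must lie outside $J$. Hence there is a last point $x$ of $M$ in $A$, and a first point $y\in B$ after $x$. Choose $c\in U$ and $d\in V$ on $M$ with $x<c<d<y$. Then $M[c,d]$ misses $A\cup B$, and $M[c,q]$ misses $A$. Also $M[p,d]$ is crooked, since all its points in $A\cup B$ lie in $J$.

Apply Claim \ref{fold} to $M$, $c$ and $d$, with a sufficiently small constant. We get an arc $K'\subset N_\epsilon(K[a,s'])$ from $a'\in N_\epsilon(a)$ to $b'\in N_\epsilon(s')$ such that $d'\in V$, $c'\in U$, the arc $K'[a',d']$ is crooked, $K'[d',c']$ misses $A\cup B$, and $K'[c',b']$ misses $A$. Any subarc of $K'$ from $A$ to $B$ starts in $K'[a',d']$. Either it is contained in this crooked arc, or it passes through $d'\in V$ and afterwards through $c'\in U$. In neither case is it bad. Thus $K'$ is crooked and $s'$ is good.
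\end{proof}

Let $\mathcal{A}$ be the closure in $C(X)$ of the set of arcs. Fix a countable base of $X$, and consider the tests in which $U,V$ are basic sets and $A,B$ are closures of basic sets. For each such test the crooked members of $\mathcal{A}$ form an open set, which is dense by Claim \ref{crooked}. For each $n$, the nondegenerate members of $\mathcal{A}$ that admit a map to $[0,1]$ with all fibers of diameter less than $1/n$ also form an open dense set. By the Baire Theorem, the intersection of all these sets is dense in $\mathcal{A}$.

Let $Y$ belong to this intersection. Then $Y$ is nondegenerate and arc-like. Suppose that $P,Q\subset Y$ are intersecting continua with points $x\in P\setminus Q$ and $y\in Q\setminus P$. One of our tests has $x\in A$, $y\in B$ and $U\cap Q=V\cap P=\emptyset$, and $Y$ is not crooked for it, a contradiction. So $Y$ is hereditarily indecomposable, and is therefore a pseudo-arc. This proves Lemma \ref{flexible}.
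\end{proof}

The three theorems now follow.

\begin{proof}(of Theorem \ref{pseudo})
By Lemma \ref{solenoid} the curve $X$ has no bottleneck, so Lemma \ref{flexible} applies.
\end{proof}

\begin{proof}(of Theorem \ref{local})
Suppose that a nonempty open set $O\subset X$ contains no nondegenerate indecomposable continuum. By a theorem of Bing \cite{BingHigher}, every compact metric space of dimension at least $2$ contains a nondegenerate hereditarily indecomposable continuum. Hence compact subsets of $O$ have dimension at most $1$, and by homogeneity $X$ is a curve. By (F3) the set $O$ contains a nondegenerate continuum, so by Proposition \ref{arcs} it contains an arc. Since $X$ is not a solenoid, Theorem \ref{pseudo} gives a pseudo-arc in $O$, a contradiction.
\end{proof}

\begin{proof}(of Theorem \ref{main})
By Theorem \ref{local}, $X$ is a solenoid. Being decomposable, it is a circle.
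\end{proof}

\begin{remark}
In contrast with the main result of \cite{BPSS}, our theorems do not extend to continuously homogeneous continua. The arc is continuously homogeneous, and it violates the conclusions of all three.
\end{remark}

We expect that the indecomposable continua in Theorem \ref{local} can always be taken to be hereditarily indecomposable (cf. the problems in \cite{Prajs}).

\begin{conjecture}\label{conj}
Every nondegenerate homogeneous continuum that is not a solenoid contains a nondegenerate hereditarily indecomposable continuum.
\end{conjecture}

By Bing's theorem and Theorem \ref{pseudo}, Conjecture \ref{conj} remains open only for curves that contain no arc. For those our method gives arbitrarily small indecomposable subcontinua, but no control over their subcontinua.

\end{document}
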